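# On the rank part of the Mazur–Tate conjecture over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a modular elliptic curve without complex multiplication over a totally real field. For a set of primes $p$ of density one we prove the $p$-part of the vanishing conjecture of Mazur and Tate for all Stickelberger elements of $A$, whatever the rank of $A$. The proof uses toric periods over cyclic extensions and separates the factors of the resulting $L$-functions by means of Kolyvagin primes.

**Contents.** Introduction · 1. Selmer complexes and families · 2. Base change · References

## Introduction

Let $F$ be a totally real number field and $A$ a modular elliptic curve over $F$ of conductor $\mathfrak n$ without complex multiplication. Let $L/F$ be a finite abelian extension with Galois group $G$, whose ramification is bounded by an ideal $\mathfrak m$. Bergunde and Gehrmann [BG] attach to an integral newform of $A$ and the trivial sign a Stickelberger element
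$$\Theta_{\mathfrak m}(L/F)\in\mathbb Z[G].$$
It interpolates the values $L(A,\chi,1)$. For $F=\mathbb Q$ it is, up to normalization, the element of Mazur and Tate [MT].

Let $I\subseteq\mathbb Z_p[G]$ be the augmentation ideal, and let $\operatorname{ord}_{\mathbb Z_p}(\Theta)$ be the supremum of all $r$ with $\Theta\in I^r$. For a prime $v$ with decomposition group $G_v$ put $I_v=\ker(\mathbb Z_p[G]\to\mathbb Z_p[G/G_v])$. Let $S_{\mathfrak m}$ be the set of split multiplicative primes of $A$ dividing $\mathfrak m$. The $p$-part of the prediction of [MT], transposed to $F$, reads as follows.

**Conjecture (Mazur–Tate).** $\operatorname{ord}_{\mathbb Z_p}\Theta_{\mathfrak m}(L/F)\ \ge\ \operatorname{rank}A(F)+|S_{\mathfrak m}|.$

The main theorem of [BG] places a non-zero integer multiple of $\Theta_{\mathfrak m}(L/F)$ in $\prod_{v\in S_{\mathfrak m}}I_v$. This accounts for the second summand only. For $F=\mathbb Q$ the rank was treated by Ota [Ot], and both summands together by Bullach and Honnor [BH], under hypotheses on $p$. Their proofs rest on Kato's Euler system, of which no analogue over a general totally real field is known to us.

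Let $r_p\ge\operatorname{rank}A(F)$ be the corank of $\operatorname{Sel}_{p^\infty}(A/F)$. We prove the following.

**Theorem.** *There is a set $\mathcal P$ of prime numbers of density one, depending only on $A/F$, such that*
$$\operatorname{ord}_{\mathbb Z_p}\Theta_{\mathfrak m}(L/F)\ \ge\ r_p+|S_{\mathfrak m}|$$
*for all $p\in\mathcal P$ and all $L$ and $\mathfrak m$. If $G$ is a $p$-group, then $\Theta_{\mathfrak m}(L/F)\in I^{r_p}\prod_{v\in S_{\mathfrak m}}I_v$.*

There is no condition on $F$, the root number, the conductor or the modulus, which may be divisible by $p$. We do not reach all but finitely many $p$. In particular, $\mathcal P$ contains no prime lying below a supersingular prime of $A$.

The paper is organized as follows. In Chapter 1 we reduce the theorem to an equivariant main conjecture (Proposition 1.2), following the approach of [BH] over $\mathbb Q$. We then show that a failure of this main conjecture can be moved onto a prescribed subvariety of a larger family of characters (Proposition 1.6). The families are patched in the manner of Taylor and Wiles, from primes chosen as in Mazur and Rubin [MR]. Sweeting [Sw] patches Kolyvagin primes in a similar way.

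In Chapter 2 we apply the method of Bertolini and Darmon [BD], as extended by Longo [Lo], Nekovář [Ne2] and Wang [Wg], over cyclic totally real extensions. It shows that a non-zero Selmer class for a character forces the vanishing of a *product* of $L$-functions (Corollary 2.3). Proposition 1.6 identifies the factor that vanishes. With theorems of Hung [Hu] and Wan [Wa] this proves the main conjecture over a CM field, and Proposition 1.6 then lets us descend to $F$. Base change was used for main conjectures over $\mathbb Q$ in [Wa] and [BCS], where Euler systems separate the factors.

**Notions and notations.** We fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. We write $\mathcal O$ for the integers of a finite extension of $\mathbb Q_p$, enlarged when necessary, with uniformizer $\varpi$ and residue field $\mathbb F$, and put $\mathcal O_n=\mathcal O/\varpi^n$. The sign $\doteq$ means equality up to a unit. For a prime $v$ we write $q_v$ for its norm, $\pi_v$ for a uniformizer, $U_v^{(m)}$ for the higher unit groups and $\sigma_v=\operatorname{rec}(\pi_v)$ for an arithmetic Frobenius.

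Let $\Gamma\cong\mathbb Z_p^b$. An element of $\Gamma\setminus p\Gamma$ is called primitive. We use three facts about power series.

* **(P1)** For primitive $\gamma$ the element $\gamma-1$ is prime in $\mathbb F[[\Gamma]]$. So a non-zero element stays non-zero modulo $\gamma-1$ for all $\gamma$ outside finitely many lines. By induction it has non-zero image under some surjection $\Gamma\to\mathbb Z_p$.
* **(P2)** Let $G$ be a finite abelian $p$-group and $f,f'\in\mathbb Z_p[G][[\Gamma]]$, where $f$ has non-zero image in $\mathbb F_p[[\Gamma]]$. If $\chi(f)\mid\chi(f')$ for all characters $\chi$ of $G$, then $f\mid f'$. Indeed, $f$ divides $|G|f'$ and is not a zero divisor modulo $p$.
* **(P3)** Coprime elements of $\mathcal O[[Y,Z_1,\dots,Z_j]][1/p]$ stay coprime under $Y\mapsto\zeta-1$ for all but finitely many $\zeta\in\mu_{p^\infty}$. Otherwise infinitely many primes of height two would contain both.

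## 1. Selmer complexes and families

### 1.1. Auxiliary fields

Choose coprime fundamental discriminants $D_1>1$ and $D_2<0$, prime to $2d_FN(\mathfrak n)$, such that all primes dividing $2d_FN(\mathfrak n)D_1$ split in $\mathbb Q(\sqrt{D_2})$. Put $K^+=F(\sqrt{D_1})$ and $K=K^+(\sqrt{D_2})$. In this chapter $(E,k)$ is one of the pairs
$$(A,K),\quad (A,K^+),\quad (A^{D_2},K^+),\quad (A,F),\quad (A^{D_1},F),$$
where superscripts denote quadratic twists.

Let $p$ be a prime that splits completely in $\mathbb Q(\sqrt{D_1},\sqrt{D_2})$ and such that $A$ has good ordinary reduction at all $v\mid p$. After discarding finitely many $p$ we may assume:

* $p\nmid 30\,h_Kd_K$, and $p\nmid q_v+1$ for the primes $v\mid\mathfrak n$ of $K^+$;
* $G_K\to\operatorname{Aut}(T_pA)$ is surjective (Serre);
* $p$ is prime to the orders of all geometric component groups of the curves $E$.

Finitely many further $p$ will be discarded in Chapter 2.

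For a finite set $\Sigma$ of primes of $k$, let $\mathcal G_\Sigma$ be the Galois group of the maximal abelian pro-$p$ extension unramified outside $\Sigma$. The ring $\Lambda_\Sigma=\mathbb Z_p[[\mathcal G_\Sigma]]$ is local. We write $\Sigma_p$ for the set of primes above $p$.

### 1.2. Equivariant $p$-adic $L$-functions

In this section we turn Stickelberger elements into elements of $\Lambda_\Sigma$.

The automorphic representation of $E/k$ is cuspidal and cohomological. Its eigenspace of trivial sign in compactly supported cohomology, in degree the number of infinite places, is a line defined over $\mathbb Q$. Hence the periods of the newform over all toric cycles lie in a single group $\mathbb Z\Omega$, with $\Omega=\Omega(E,k)\in\mathbb C^*$. This gives elements $\Theta_{\mathfrak m}$ in the integral group rings of the ray class groups. See [BG, §2] for totally real $k$, and [Hi], [Dp] for general $k$.

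We multiply $\Theta_{\mathfrak m}$ by a suitable group element. Unfolding the period integral then gives, for $\chi$ of odd order,
$$\chi(\Theta_{\mathfrak m})=\Omega^{-1}L^{(\mathfrak m)}(E,\chi,1)\prod_{v^m\|\mathfrak m}Z_v(m),\qquad
Z_v(m)=\sum_{j\ge0}\frac{a(v^j)}{q_v^{j}}\sum_{u\in U_v^{(0)}/U_v^{(m)}}(\mathbf e_v\chi_v)(u\pi_v^{j-m}).$$
Here the $a(v^j)$ are the coefficients of $L(E,s)$ and $\mathbf e_v$ is an additive character of conductor zero. The superscript $(\mathfrak m)$ removes Euler factors.

Put $a_v=a(v)$. Let $\mathbb 1_v$ be $1$ at good primes and $0$ at bad primes, and let $\nu_m=\sum_{u\in U_v^{(m-1)}/U_v^{(m)}}\operatorname{rec}(u)$. We regard all these expressions as functions of $\chi$. Let $c$ be the conductor exponent of $\chi_v$. If $c\geq1$, then $Z_v(c)$ is the Gauss sum $\mathfrak g_v(\chi)$. If $c=0$, then $Z_v(0)$ is the Euler factor. Summing over $u$ gives
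$$\begin{aligned}Z_v(1)&=-q_v\sigma_v^{-1}+(q_v-1)\sigma_v^{-1}Z_v(0)&&(c=0),\\ Z_v(m+1)&=a_vZ_v(m)-\mathbb 1_v\nu_mZ_v(m-1)&&(m\ge\max(1,c)).\end{aligned}\tag{1.1}$$
The product $\nu_mZ_v(m-1)$ is read as $0$ if $c=m$.

From now on all characters have pro-$p$ image. For $v\nmid p$ we then have $c\le1$, and we put
$$P_v=1-\frac{a_v}{q_v}\sigma_v+\frac{\mathbb 1_v}{q_v}\sigma_v^2,\qquad
\mathcal E_v=Z_v(1)-\sigma_v^{-1}\nu_1Z_v(0)=\sum_{u\in U_v^{(0)}/U_v^{(1)}}\bigl(\mathbf e_v(u/\pi_v)-1\bigr)\operatorname{rec}(u/\pi_v).$$
The last sum has augmentation $-q_v$, so it is a unit of $\mathcal O[[\mathcal G_\Sigma]]$.

For $v\mid p$ let $\alpha_v$ be the unit root of $X^2-a_vX+q_v$, and put
$$P_v=(1-\alpha_v^{-1}\sigma_v)(1-\alpha_v^{-1}\sigma_v^{-1}),\qquad \mathcal E_v=\alpha_v^{-m}\bigl(Z_v(m)-\alpha_v^{-1}\nu_mZ_v(m-1)\bigr).$$
By (1.1), $\mathcal E_v$ is independent of $m\ge\max(1,c)$. It equals $\alpha_v^{-c}\mathfrak g_v(\chi)$ if $c\ge1$, and $P_vZ_v(0)$ if $c=0$.

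The same integral combinations of the $\Theta_{\mathfrak m}$ define $\mathcal L_\Sigma\in\Lambda_\Sigma$ with
$$\chi(\mathcal L_\Sigma)=\Omega^{-1}L^{(\Sigma)}(E,\chi,1)\prod_{v\in\Sigma}\mathcal E_v(\chi).\tag{1.2}$$
For $v\notin\Sigma$ it follows that
$$\mathcal L_{\Sigma\cup\{v\}}\doteq P_v\mathcal L_\Sigma\quad\text{in }\Lambda_\Sigma.\tag{1.3}$$
No character of finite order kills $P_v$, so $P_v$ is not a zero divisor.

### 1.3. Determinants of Selmer complexes

Let $T=T_pE$. For $v\mid p$ let $0\to T^+\to T\to T^-\to0$ be the ordinary filtration. For a character $x$ with values in a ring $R$ we write $T(x)=T\otimes R(x)$.

Let $\mathbf T$ be the twist of $T$ by the inverse of the tautological character $G_k\to\Lambda_\Sigma^*$. Let $C_\Sigma$ be its Selmer complex [Ne1] for the following local conditions:

* for $v\notin\Sigma$, the finite condition $R\Gamma_f$, which is unramified cohomology if $v\nmid p$ and the Fontaine–Laffaille complex if $v\mid p$;
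* for $v\in\Sigma\setminus\Sigma_p$, the zero complex;
* for $v\in\Sigma\cap\Sigma_p$, the complex $R\Gamma(k_v,\mathbf T^+)$.

By our assumptions on $p$, the finite conditions are perfect, self-dual and compatible with change of coefficients. For $x$ with values in $\mathcal O_m$, the finite condition for $T(x)$ pulls back to the finite condition for its submodule $T\otimes\mathbb F$.

Let $\operatorname{Sel}_\Sigma(x)\subseteq H^1(k,T(x))$ consist of the classes that are finite outside $\Sigma$ and come from $H^1(k_v,T^+(x))$ at all $v\in\Sigma\cap\Sigma_p$.

**Lemma 1.1.**

1. *$C_\Sigma$ is represented by a square matrix $\Delta_\Sigma$ in degrees $1$ and $2$, of size bounded in terms of $|\Sigma|$. We put $d_\Sigma=\det\Delta_\Sigma$.*
2. *For a character $x$ of $\mathcal G_\Sigma$ with values in $\mathcal O_m$ or $\mathcal O_m[\epsilon]/(\epsilon^2)$ there is an exact sequence*
$$0\to\bigoplus_{v\in\Sigma\cap\Sigma_p}H^0(k_v,T^-(x))\to(\operatorname{coker}x(\Delta_\Sigma))^\vee\to\operatorname{Sel}_\Sigma(x)\to0.$$
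3. *For $v\notin\Sigma$ we have $d_{\Sigma\cup\{v\}}\doteq P_vd_\Sigma$ in $\Lambda_\Sigma$.*

*Proof.* The complex is perfect of Euler characteristic zero. Since $E(k)[p]=0$, its reduction modulo the maximal ideal has no cohomology in degrees $0$ and $3$. This gives the matrix. Part (2) is Poitou–Tate duality [Ne1, §6.3], and its case $m=1$ bounds the size of a minimal matrix.

For (3) we use that determinants are multiplicative in exact triangles. If $v\nmid p$, the finite condition is a two-term complex in degrees $0,1$ with determinant $\det(1-\operatorname{Frob}_v\mid\mathbf T^{\text{inertia}})\doteq P_v$. If $v\mid p$, then $R\Gamma_f(\mathbf T^+)$ maps to $R\Gamma_f(\mathbf T)$ and to $R\Gamma(\mathbf T^+)$. The first cone is given by $1-\alpha_v\sigma_v^{-1}$ in degrees $0,1$, the second by $1-\alpha_v^{-1}\sigma_v^{-1}$ in degrees $1,2$. ∎

### 1.4. A criterion for the order of vanishing

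In this section $(E,k)=(A,F)$.

**Proposition 1.2.** *Suppose that $d_\Sigma\mid\mathcal L_\Sigma$ for all $\Sigma$. Then $\Theta_{\mathfrak m}(L/F)\in I^{r_p}\prod_{v\in S_{\mathfrak m}}I_v$ for every abelian $p$-extension $L/F$.*

*Proof.* Put $S=S_{\mathfrak m}$. For $v\in S$ let $\beta_v$ be the function that equals $1$ on characters ramified at $v$ and $(1-\sigma_v)/(q_v-\sigma_v)$ on the others. By (1.1), $Z_v(m)=\beta_v\mathcal E_v$ for all $m\ge1$.

For the other $v\mid\mathfrak m$, let $\mathrm N_v$ be the sum of the elements of the inertia group in $G$. Induction on $m$, using (1.1) and the definition of $\mathcal E_v$, gives
$$Z_v(m)\in\mathbb Z_p[G]\,\mathcal E_v+\mathbb Z_p[G]\,\mathrm N_vZ_v(0).$$
Put $\beta=\prod_{v\in S}\beta_v$. Then $\Theta_{\mathfrak m}(L/F)$ is a $\mathbb Z_p[G]$-combination of the elements $\beta\mathcal L_\Sigma\prod_{v\mid\mathfrak m,\,v\notin\Sigma}\mathrm N_v$ with $S\subseteq\Sigma\subseteq\{v\mid\mathfrak m\}$. It therefore suffices to prove $\beta d_\Sigma\in I^{r_p}\prod_{v\in S}I_v$, with the ideals formed in $\Lambda=\Lambda_\Sigma$.

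At $v\in S$, Tate's uniformization gives $\Lambda(1)\subseteq\mathbf T$. Using its cohomology as local condition we get a complex $C$ and a triangle
$$C_\Sigma\to C\to\bigoplus_{v\in S}R\Gamma(F_v,\Lambda(1)).$$
As before, $C$ is represented by a square matrix $\Delta$. Let $t$ generate the inertia group at $v$. Then $R\Gamma(F_v,\Lambda(1))$ is the fibre of $1-\operatorname{Frob}_v$ on $[\Lambda\xrightarrow{t-1}\Lambda]$. Frobenius acts by $\varphi_0=q_v\sigma_v^{-1}$ on the first term and by $\varphi_1=\varphi_0(1+t+\dots+t^{q_v-1})^{-1}$ on the second. Since $(1-\varphi_1)/(1-\varphi_0)=\beta_v$, we get $\det\Delta\doteq\beta d_\Sigma$.

The module $H^2(C)$ surjects onto $\bigoplus_{v\in S}H^2(F_v,\Lambda(1))=\bigoplus_{v\in S}\Lambda/I_v$. After a change of basis, $\Delta$ therefore has, for each $v\in S$, a separate row with entries in $I_v$.

At the trivial character and with $\mathbb Q_p$-coefficients, $H^1(C_\Sigma)$ has dimension $r_p$. For $v\in S$ we have $\dim H^1(F_v,\mathbb Q_p(1))=1$ and $H^1(F_v,T\otimes\mathbb Q_p)=0$. Hence $H^1(C)$ has dimension $r_p+|S|$, which is thus the corank of $\Delta\bmod I$. Row operations over $\mathbb Z_p$ on the remaining rows now produce $r_p$ further rows with entries in $I$. ∎

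### 1.5. Kolyvagin primes

Put $k_n=k(\mu_{p^n},(\mathcal O_k^*)^{1/p^n})$. Let $\lambda\nmid p$ split completely in $k_n$. Since $p\nmid h_k$, class field theory gives a surjection $\kappa_\lambda\colon\mathcal G_{\{\lambda\}}\to\mathbb Z/p^n$ that is totally ramified at $\lambda$.

For any abelian extension $N/k$, the fields $k_n$, $N(\mu_{p^n})$ and $k(E[p^n])$ are linearly disjoint over $k(\mu_{p^n})$. Indeed, $\operatorname{Gal}(k(\mu_{p^n})/k)$ acts on the first Galois group by the cyclotomic character and on the second trivially. The third is the perfect group $\operatorname{SL}_2(\mathbb Z/p^n)$.

**Lemma 1.3.** *Given $\Sigma$ and $n$, there are infinitely many primes $\mathfrak r$, split completely in $k_n$, such that $p\mid a_{\mathfrak r}$ and $\kappa_{\mathfrak r}(\sigma_v)$ is a unit for all $v\in\Sigma$.*

*Proof.* Write $v^{h_k}=(b_v)$. The last condition says that $b_v$ is not a $p$-th power modulo $\mathfrak r$. By Kummer theory the $b_v$ are independent in $k_n^*/k_n^{*p}$. Now apply Chebotarev's theorem. ∎

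The factor $P_{\mathfrak r}$ is a unit, and remains so after a quadratic twist or a quadratic base change.

A *Kolyvagin prime of level $n$* is a good prime $\lambda$ of degree one that splits completely in $k_n$ and whose Frobenius $\varphi$ acts on $E[p^n]$ by a conjugate of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

Let $x$ be a character with values in $\mathcal O_m$, $m\le n$, which is trivial at such a $\lambda$. A local class $s$ is determined by $s(\varphi)\in T(x)/(\varphi-1)$ and by its value in $T(x)^\varphi$ on a generator of tame inertia. Both modules are free of rank one. We call $s$ *transverse* if $s(\varphi)=0$.

Let $\kappa$ be a $\mathbb Z/p^n$-valued character that is totally ramified at $\lambda$. In $H^2(k_\lambda,T(x))\cong T(x)/(\varphi-1)$, the class $\kappa\cup s$ is a unit multiple of $s(\varphi)$. Hence:
$$\text{a class that lifts to }H^1\bigl(k,T(x(1+\epsilon\kappa))\bigr)\text{ is transverse at }\lambda.\tag{1.4}$$

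Put $f_v=[k_v:\mathbb Q_p]$ for $v\mid p$, and $f_v=0$ otherwise. The next lemma is a variant of [MR, §§3.6, 4.1].

**Lemma 1.4.** *Let $x\colon\mathcal G_\Sigma\to\mathcal O_m^*$ with $m\le n$. Let $\mathcal F$ be a Selmer structure on $T(x)$ that is finite outside $\Sigma$ and whose condition at each $v\in\Sigma$ is generated by $f_v$ elements. Let $N/k$ be a finite abelian extension through which $x$ factors, and let $\tau\in G_{k(\mu_{p^\infty})}$ satisfy $x(\tau)=1$.*

*Then there is a set $Q$ of Kolyvagin primes of level $n$ with Frobenius $\tau|_N$, of size bounded in terms of $|\Sigma|$, such that $H^1_{\mathcal F(Q)}(k,T(x))=0$. Here $\mathcal F(Q)$ is $\mathcal F$ with the transverse condition at $Q$. The residue characteristics can be taken distinct and arbitrarily large.*

*Proof.* Pull $\mathcal F(Q)$ back to $\bar T=T\otimes\mathbb F\subseteq T(x)$. The resulting Selmer group is the $\varpi$-torsion of $H^1_{\mathcal F(Q)}(k,T(x))$. Each local condition has dimension at most $\dim H^0(k_v,\bar T)+f_v$. By the Greenberg–Wiles formula, if this Selmer group contains some $s\ne0$, then the dual Selmer group contains some $s^*\neq0$.

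Let $N'=Nk_n(E[p^n])$. Choose $\tau'\in G_{k_n}$ that agrees with $\tau$ on $N$ and acts on $E[p^n]$ by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. A central element of $\operatorname{Gal}(N'/k)$ acts on $\bar T$ by $-1$. So $s$ and $s^*$ restrict to non-zero homomorphisms on $G_{N'}$, and their images span $\bar T$.

The set of $y\in G_{N'}$ with $s(y\tau')\in(\tau'-1)\bar T$ is thus empty or a coset of index at least $p$. The same holds for $s^*$, and two such cosets do not cover $G_{N'}$. Chebotarev's theorem gives a Kolyvagin prime $\lambda$ at which both classes are non-zero.

By reciprocity with $s^*$, a class satisfying all conditions away from $\lambda$ is unramified at $\lambda$. If it is also transverse, it vanishes at $\lambda$. So adding $\lambda$ to $Q$ lowers the dimension of the residual Selmer group. The initial dimension is bounded in terms of $|\Sigma|$. ∎

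### 1.6. Families

We fix a non-principal ultrafilter on $\mathbb N$. Limits are taken along it, and assertions about $n$ are meant for all $n$ in a member of it.

A *limit prime* is a sequence $v=(v_n)$ of primes, and usual primes are constant sequences. It is a Kolyvagin limit prime if $v_n$ is a Kolyvagin prime of level $n$.

Let $\Sigma$ be a finite set of limit primes and $\Gamma\cong\mathbb Z_p^b$. A *family* $\xi=\chi\Psi$ consists of a fixed character $\chi$ of finite order, unramified outside $\Sigma$, and homomorphisms $\Psi_n\colon\mathcal G_{\Sigma_n}\to\Gamma/\Gamma_n$ with $\Gamma_n\subseteq p^n\Gamma$. By compactness we can define
$$d(\xi)=\lim(\chi\Psi_n)(d_{\Sigma_n}),\qquad \mathcal L(\xi)=\lim(\chi\Psi_n)(\mathcal L_{\Sigma_n})\qquad\text{in }\mathcal O[[\Gamma]].$$
The matrices $\Delta_{\Sigma_n}$ have bounded size, so they have a limit too. Divisibilities, (1.3) and Lemma 1.1(3) pass to the limit. At a Kolyvagin limit prime we get $P_\lambda=(1-\sigma_\lambda)^2$.

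A *point* is a continuous character $x\colon\Gamma\to\mathcal O^*$. It gives characters $x_n=\chi\cdot(x\circ\Psi_n)$ with values in $\mathcal O_n$.

**Definition 1.5.** A limit prime $v$ is *regular* at $x$ if the groups $H^0(k_{v_n},T(x_n^{\pm1}))$ have bounded order. If $v\mid p$, we replace $T$ by $T^-$ here.

Let $\Gamma_v\subseteq\Gamma$ be the limit of the images of the decomposition groups. Looking at eigenvalues shows that $v$ is regular in the following cases.

* **(R1)** $v$ is constant, $\chi$ is ramified at $v$ and $\Psi$ is not.
* **(R2)** $v\nmid p$ and $E(k_{v_n})[p]=0$.
* **(R3)** $v$ is a Kolyvagin limit prime, $\chi$ is trivial at $v$, and $x|_{\Gamma_v}\ne1$.
* **(R4)** $v\mid p$ and $x|_{\Gamma_v}$ avoids at most two exceptional characters.

For (R1) note that the eigenvalues of inertia on $T$ at $v\nmid p$ are twelfth roots of unity.

**Proposition 1.6.** *Let $\xi$ be a family and $g\in\Gamma$ primitive. Let $x$ be a point with $x(g)=1$ at which all $v\in\Sigma$ are regular. Let $\tau_n\in G_{k(\mu_{p^\infty})}$ satisfy $\chi(\tau_n)=1$ and $\Psi_n(\tau_n)=g$. Let $N_n/k$ be finite abelian extensions through which $\chi$ and $\Psi_n\bmod p^n$ factor. Then there are Kolyvagin limit primes $\lambda_1,\dots,\lambda_e$, with Frobenius $\tau_n|_{N_n}$, that have the following property.*

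*Let $\kappa_i$ be either $\kappa_{\lambda_i}$, or the sum of $\kappa_{\lambda_i}$ and a character ramified only at a further limit prime $\lambda_i'\nmid p$. We assume that the $\lambda_i'$ are distinct and regular at $x$, and that $P_{\lambda_i'}(\xi)\neq0$. Consider the family*
$$\xi'=\xi\prod_i(1+X_i)^{\kappa_i}\quad\text{over}\quad\mathcal O[[\Gamma]][[X_1,\dots,X_e]].$$
*If $d(\xi)\nmid\mathcal L(\xi)$ in the local ring at $x$, then there is an irreducible $h\in(g-1,X_1,\dots,X_e)$ with $h\mid d(\xi')$ and $h\nmid\mathcal L(\xi')$.*

*Proof.* By regularity and local duality, $H^1(k_{v_n},T(x_n))$ is bounded for $v\in\Sigma\setminus\Sigma_p$. For $v\in\Sigma\cap\Sigma_p$, the complex $R\Gamma(k_v,T^+(x_n))$ has the form $\mathcal O_n^{f_v+j}\to\mathcal O_n^{j}$ with bounded cokernel. So its $H^1$ has a submodule of bounded index with $f_v$ generators.

Use the images of these submodules, and the zero condition on $\Sigma\setminus\Sigma_p$, in Lemma 1.4. We obtain $\lambda_1,\dots,\lambda_e$. Let $\Sigma'$ be the set of limit primes of $\xi'$. The classes in $\operatorname{Sel}_{\Sigma_n'}(x_n)$ that are transverse at all $\lambda_i$ then form a group of bounded order.

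Hence $\operatorname{Sel}_{\Sigma'_n}(x_n)$ maps to $\mathcal O_n^e$ with bounded kernel. Put $\kappa=\sum\kappa_i$. By (1.4), the group $\epsilon\cdot\operatorname{Sel}_{\Sigma'_n}(x_n(1+\epsilon\kappa))$ is bounded as well.

Let $\mathcal C$ be the cokernel over $\mathcal O[[X]]$ of the limit matrix at $(x,X,\dots,X)$. By Lemma 1.1(2), the module $\mathcal C/X\mathcal C$ has rank at most $e$ and $X\mathcal C/X^2\mathcal C$ is finite. So $\mathcal C$ has length at most $e$ at the prime $(X)$, that is,
$$\operatorname{ord}_{X=0}d(\xi')(x,X,\dots,X)\le e.\tag{1.5}$$

Now work modulo $g-1$, and write $\mathfrak X=(X_1,\dots,X_e)$. For $J\subseteq\{1,\dots,e\}$, let $d_J$ be formed like $d(\xi')$ using only the indices in $J$. Setting $X_i=0$ turns $d_J$ into a multiple of $P_{\lambda_i}d_{J\setminus\{i\}}$, and $P_{\lambda_i}\in\mathfrak X^2$. By induction on $|J|$, every monomial of degree at most $|J|$ in $d_J$ is divisible by all $X_i$ with $i\in J$. Thus
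$$d(\xi')\equiv\delta X_1\cdots X_e\mod (g-1,\mathfrak X^{e+1}),$$
and $\delta(x)\ne0$ by (1.5).

Localize at $(x,0)$. Initial forms for the $\mathfrak X$-adic filtration modulo $g-1$ are multiplicative. So the initial form of an irreducible factor of $d(\xi')$ through $(x,0)$ is a unit times a non-empty product of distinct $X_i$. Every such factor is therefore simple and lies in $(g-1,\mathfrak X)$.

If all these factors divided $\mathcal L(\xi')$, then $d(\xi')$ would divide $\mathcal L(\xi')$ at $(x,0)$. Setting all $X_i=0$ and cancelling the non-zero Euler factors would give $d(\xi)\mid\mathcal L(\xi)$ at $x$. ∎

**Remark 1.7.** Suppose that $b\geq2$, that $d(\xi)\nmid\mathcal L(\xi)$, and that $d(\xi)\notin(\varpi,g-1)$. Some irreducible $h_0$ occurs more often in $d(\xi)$ than in $\mathcal L(\xi)$, and the divisibility fails at every zero of $h_0$. By Weierstrass preparation the set $\{h_0=0,\ g=1\}$ is non-empty of dimension $b-2$. We will choose $x$ in this set.

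## 2. Base change

### 2.1. Toric periods and Selmer classes

Let $M^+/K^+$ be a cyclic $p$-extension and put $M=M^+K$. By cyclic base change $A/M^+$ is modular.

The degree of $M^+$ is even, so there is a totally definite quaternion algebra $B$ over $M^+$ split at all finite places. Let $U$ be the adelic unit group of an Eichler order whose level is the conductor of $A/M^+$. Let $\phi$ be the primitive $\mathbb Z$-valued eigenfunction attached to $A$ on
$$\mathcal X=B^*\backslash\widehat B^*/\widehat{M^+}{}^*U.$$

Let $\mathfrak c$ be an ideal of $M^+$ prime to $p\mathfrak n$. Let $H_m/M$ be the ring class field of conductor $\mathfrak cp^m$, defined modulo the ideles of $M^+$, and put $H_\infty=\bigcup H_m$. Let $z_m$ be the usual $\alpha$-stabilized combination of Gross points of conductor dividing $\mathfrak cp^m$. The theta element is
$$\vartheta=\lim_m\sum_{\sigma\in\operatorname{Gal}(H_m/M)}\phi(\sigma z_m)\,\sigma\in\mathbb Z_p[[\operatorname{Gal}(H_\infty/M)]].$$

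Let $\psi$ have conductor $\mathfrak c\prod_{w\mid p}w^{m_w}$, where $w$ runs over primes of $M^+$ and all $m_w$ are large. The explicit Waldspurger formula [CST, Theorem 1.8] gives
$$\psi(\vartheta)\psi^{-1}(\vartheta)=C\,L(A/M,\psi,1)\prod_{w\mid p}(q_w\alpha_w^{-2})^{m_w},\tag{2.1}$$
with $C\neq0$ independent of $\psi$ and $p$.

The following is the first step of the argument of [BD]. We give a proof that needs no multiplicity one hypothesis and allows $p$ to ramify in $M^+$.

**Proposition 2.1.** *Let $R$ be $\mathcal O$ or $\mathbb F_p[[Y]]$, with uniformizer $\varpi$, and let $\psi\colon\operatorname{Gal}(H_\infty/M)\to1+\varpi R$ be a character. Suppose that a non-zero $s\in H^1(M,T(\psi))$ is unramified outside $p$ and comes from $T^+(\psi)$ at all places above $p$. Then $\psi(\vartheta)\psi^{-1}(\vartheta)=0$.*

*Proof.* Write $s=\varpi^as_0$, where $s_0$ has non-zero reduction $\bar s_0$. Fix $n$.

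*Choice of a prime.* The groups $G_M$ and $G_{M^+}$ have the same image in $\operatorname{GL}_2(\mathbb Z_p)$, a normal subgroup of $p$-power index. Choose $\delta=\pm1$ such that $\bar s_0$ has a non-zero $\delta$-component under $\operatorname{Gal}(M/M^+)$. Choose $\tau\in G_{M^+}\setminus G_M$ acting on $T$ by $\delta\operatorname{diag}(1,t)$ with $t^2\not\equiv1\bmod p$.

As in Lemma 1.4, we can alter $\tau$ by an element of $G_{M(A[p^n])}$ and apply Chebotarev's theorem. This gives a prime $\ell$ of $M^+$, inert in $M$, such that
$$q_\ell^2\not\equiv1\bmod p,\qquad a_\ell\equiv\delta(q_\ell+1)\bmod p^n,$$
and $\bar s_0$ is non-zero at $\lambda=\ell\mathcal O_M$. The prime $\lambda$ splits completely in $H_\infty$.

Let $P$ generate $A(M_\lambda)[p^n]\cong\mathbb Z/p^n$. Modulo $\varpi^n$, the class $s_\lambda$ is the unramified homomorphism sending Frobenius to $P\otimes\varpi^au$, for a unit $u$.

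*The Shimura curve.* Interchange the invariants of $B$ at $\ell$ and at one real place. Let $J$ be the Jacobian of the corresponding Shimura curve, with trivial central character and level $U$ away from $\ell$. It has good reduction outside $\ell\mathfrak n$. We use the following consequences of the Čerednik–Drinfeld uniformization ([Ne2, §1]; see also [Wg, §§4–6]).

* Over $M_\lambda$ the reduction of $J$ is split toric. The dual graph is a quotient of copies of the Bruhat–Tits tree, with vertex set $\mathcal X\times\mathbb Z/2$.
* Gross points of conductor prime to $\ell$ lift to CM points, equivariantly for the Galois and Hecke actions. A lift reduces to the component of the corresponding vertex in $\mathcal X\times\{0\}$.

The stabilizers in this graph have order prime to $p$, since $[M^+(\mu_p):M^+]>2$. The function $(b,i)\mapsto\delta^i\phi(b)$ is harmonic modulo $p^n$. It therefore defines a functional on the component group $\Phi$, and so a map $\partial\colon J(M_\lambda)\to\mathbb Z/p^n$. This map is killed by the ideal $\mathcal I$ generated by $p^n$ and the $\mathrm T_w-a_w$ with $w\nmid p\ell\mathfrak{cn}$.

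Choose such a $w$, trivial in the narrow class group, with $a_w\not\equiv q_w+1\bmod p$. Apply $(\mathrm T_w-q_w-1)/(a_w-q_w-1)$ to the lift of $z_m$. We get $\tilde z_m\in J(H_m)\otimes\mathbb Z_p$ with $\partial(\sigma\tilde z_m)=\phi(\sigma z_m)$.

*A map from $A[p^n]$ to $J$.* As $p\nmid q_\lambda-1$, both $J(M_\lambda)[p^\infty]$ and the $p$-adic completion of $J(M_\lambda)$ are isomorphic to $\Phi[p^\infty]$. Send $y\in J(M_\lambda)[p^\infty]$ to the unramified homomorphism taking Frobenius to $y$. The resulting map to $H^1(M_\lambda,J)[p^\infty]$ is injective, because unramified cohomology of $J$ is that of $\Phi$. By Tate duality both groups have the same order. Hence $\partial$ is the Tate pairing with the class of some $y\in J(M_\lambda)[\mathcal I]$.

By the Eichler–Shimura relation, every element of $G_{M^+}$ acting on $J[\mathcal I]$ satisfies its characteristic polynomial on $A[p^n]$. So $(\mathbb Z/p^n)[G_{M^+}]$ acts through its Cayley–Hamilton quotient. That quotient is $\operatorname{End}(A[p^n])$, since $A[p]$ is absolutely irreducible ([BLR], [Ch, Theorem 2.22]).

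Thus $J[\mathcal I]=A[p^n]\otimes W$ with trivial action on $W$. Being fixed by Frobenius, $y$ lies in $P\otimes W$. So there is a Galois-equivariant map $\iota\colon A[p^n]\to J$ with $\iota(P)=y$.

*Reciprocity.* Let $l\colon R/\varpi^n\to\mathbb Z/p^n$ be additive. For large $m$, the character $\psi$ is trivial modulo $\varpi^n$ over $H_m$, and we obtain $\iota_*l(s)\in H^1(H_m,J)$. After enlarging $m$, this class is locally trivial at every $w\nmid\ell$:

* If $w\nmid p\mathfrak n$, it is unramified and $J$ has good reduction.
* If $w\mid\mathfrak n$, the prime below $w$ splits in $M/M^+$. So $H_{\infty,w}$ contains the unramified $\mathbb Z_p$-extension, which kills unramified classes.
* If $w\mid p$, then $\iota$ maps $T^+/p^n$ into the formal group of $J$, because inertia acts non-trivially on $T^+/p$. The field $H_{\infty,w}$ is deeply ramified, so $H^1$ of the formal group vanishes over it [CG, §3].

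The local pairings of this class with $\tilde z_m$ sum to zero, and only the places above $\ell$ contribute. Their sum is $l(\varpi^au\,\psi^{\pm1}(\vartheta))$, with the sign fixed by conventions. As $l$ and $n$ are arbitrary, the claim follows. ∎

### 2.2. Zeros in cyclic extensions

In this section and the next, $(E,k)=(A,K)$. A set of primes of $K^+$ also denotes the set of primes of $K$ above it.

Let $\Gamma^-\cong\mathbb Z_p^{[K^+:\mathbb Q]}$ be the Galois group of the anticyclotomic extension of $K$, and let $\Gamma^{\rm cyc}$ be that of the cyclotomic $\mathbb Z_p$-extension. Every prime above $p$ has infinite inertia group in $\Gamma^-$. Every other prime that splits in $K/K^+$ has non-trivial Frobenius there.

For a character $x$ put $\mathcal L^*(x)=x(\mathcal L_{\Sigma(x)})$, where $\Sigma(x)$ consists of $\Sigma_p$ and the primes where $x$ ramifies.

Let $\chi$ be a character of $G_{K^+}$ cutting out $M^+$. Let $\psi_0$ be an anticyclotomic character of $G_K$ of $p$-power order, unramified at $\mathfrak n$. Let $\mathfrak c$ be the prime-to-$p$ conductor of $\psi_0|_{G_M}$. We let $\psi$ run over the twists of $\psi_0$ by points of $\Gamma^-$.

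**Lemma 2.2.** *Up to non-zero constants and units of $\mathcal O[[\Gamma^-]]$,*
$$\prod_{\chi'\in\langle\chi\rangle}\mathcal L^*(\chi'\psi)=\psi(\vartheta)\psi^{-1}(\vartheta),\qquad \mathcal L^*(\chi\psi)=\mathcal L^*(\chi^{-1}\psi).$$

*Proof.* By Zariski density we may assume that $\psi$ has finite order and large conductor exponent $m_v$ at every prime $v\mid p$ of $K^+$. At a ramified prime not above $p$, the Euler factor is $1$ and $\mathcal E_v$ is a unit. So the $L$-values in the first product multiply to $L(A/M,\psi,1)$.

At the two primes above $v\mid p$, the components of $\chi'\psi$ are $\chi_v'\psi_v^{\pm1}$. By [De, Lemme 4.16],
$$\mathfrak g_v(\chi_v'\psi_v^{\pm1})=\chi'_v(\pm b)\,\mathfrak g_v(\psi_v^{\pm1})$$
with $b$ independent of $\chi'$. The product of all $\chi'$ is trivial, and $\mathfrak g_v(\psi_v)\mathfrak g_v(\psi_v^{-1})=q_v^{m_v}$. Thus $v$ contributes $(q_v\alpha_v^{-2})^{[M:K]m_v}$. By the conductor formula for induced representations, this is a constant times $\prod_{w\mid v}(q_w\alpha_w^{-2})^{m_w}$. Now use (2.1).

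For the second identity put $x=\chi\psi$. Complex conjugation gives $\mathcal L^*(\chi^{-1}\psi)=\mathcal L^*(x^{-1})$. In the functional equation $L(A,x,1)=\varepsilon L(A,x^{-1},1)$, a place $v\mid p$ contributes $\mathfrak g_v(x^{-1})/\mathfrak g_v(x)$ to $\varepsilon$. What remains of $\varepsilon$ is a constant times the value of $\psi$ at a fixed idele. ∎

For $\chi=\psi_0=1$, the constant $C_0$ in the first identity is a complex number independent of $p$. In this case we use Hung's theorem [Hu, Theorem B]: for a prime $\mathfrak p\mid p$ of $K^+$, the theta element of the anticyclotomic $\mathfrak p$-extension is non-zero modulo $p$. It applies because $p$ is unramified, good and ordinary, and $A[p]$ is absolutely irreducible over $K$.

The projection of $\vartheta$ to that extension is Hung's element times the factors $P_v$ for the other $v\mid p$. These $v$ split in $K$, so their Frobenius is non-trivial and $P_v\not\equiv0\bmod p$. Hence $\vartheta\ne0$ in $\mathbb F_p[[\Gamma^-]]$.

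Evaluating at a suitable character of finite order now shows that $C_0$ is algebraic. We discard the finitely many $p$ at which it is not a unit.

**Corollary 2.3.**

1. *The images of $\mathcal L_{\Sigma_p}$ and $d_{\Sigma_p}$ in $\mathbb F_p[[\Gamma^-]]$ are non-zero.*
2. *Let $\chi\ne1$, and let $\Sigma\supseteq\Sigma_p$ contain the primes where $\chi$ or $\psi$ ramifies. If $(\chi\psi)(d_\Sigma)=0$, then $(\chi'\psi)(\mathcal L_\Sigma)=0$ for some $\chi'\in\langle\chi\rangle\setminus\{\chi^{-1}\}$.*

*Proof.* (1) The assertion on $\mathcal L_{\Sigma_p}$ has just been shown. By (P1), choose a surjection $\Gamma^-\to\mathbb Z_p$, ramified at all primes above $p$, under which $\vartheta$ has non-zero image in $\mathbb F_p[[Y]]$.

Suppose that $d_{\Sigma_p}$ has image zero. Then $C_{\Sigma_p}\otimes\mathbb F_p((Y))$ has non-zero $H^1$. This group injects into Galois cohomology, since the local invariants of the twist of $T^-$ vanish. After scaling a class we contradict Proposition 2.1.

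(2) Put $x=\chi\psi$. Suppose first that $T(x^{-1})$, or $T^-(x^{-1})$ if $v\mid p$, has non-zero invariants at some $v\in\Sigma$. Then $x$ is unramified at $v$ and $x(P_v)=0$, so $x(\mathcal L_\Sigma)=0$ by (1.3).

Otherwise the non-zero space $H^1(C_\Sigma\otimes_x\mathcal O[1/p])$ injects into $H^1(M,T(\psi^{-1}))[1/p]$. We conclude by Proposition 2.1, Lemma 2.2 and (1.3). ∎

### 2.3. The main conjecture over the CM field

We now single out the factor $\chi'=\chi$ in Corollary 2.3 and account for multiplicities. Let $\mathcal G_\Sigma^+$ denote the group $\mathcal G_\Sigma$ of the field $K^+$.

**Theorem 2.4.** *For every finite set $\Sigma\supseteq\Sigma_p$ of primes of $K^+$, we have $\mathcal L_\Sigma\doteq d_\Sigma$ in $\mathbb Z_p[[\mathcal G_\Sigma^+\times\Gamma^-]]$.*

*Proof.* *Step 1: the family.* Let $G$ be a finite quotient of $\mathcal G^+_\Sigma$. Lemma 1.3, applied over $K^+$, gives a limit prime $\mathfrak r$. Put
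$$\Gamma=\mathbb Z_p\times\Gamma^{\rm cyc}\times\Gamma^-,\qquad \Gamma_n=p^n\mathbb Z_p\times1\times1.$$
Let $\Psi$ consist of $\kappa_{\mathfrak r}$ and the natural projections. Write $1+Y$ for the generator $1$ of the first factor.

Let $\Sigma^{\rm sp}\subseteq\Sigma$ be the set of primes split in $K$. By Corollary 2.3(1), the product $d_{\Sigma^{\rm sp}}\mathcal L_{\Sigma^{\rm sp}}$ is non-zero in $\mathbb F_p[[\Gamma^-]]$. Choose a primitive $\gamma\in\Gamma^-$ such that it stays non-zero modulo $\gamma-1$. All primes outside $p$ have non-trivial Frobenius in $\Gamma^{\rm cyc}$. Therefore, for every character $\chi$ of $G$, the family $\xi=\chi\Psi$ satisfies
$$d(\xi)\notin(\varpi,Y,\gamma-1).\tag{2.2}$$

We claim that $d(\xi)\mid\mathcal L(\xi)$. For this we may delete from $\Sigma$ the primes outside $p$ where $\chi$ is unramified, as they contribute the same factor to both sides. Assume that the claim is false.

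*Step 2: a factor $h$.* Put $g=(1+Y)\gamma$ and $g'=(1+Y)\gamma^{-1}$. For $v\mid p$, inertia has infinite image in $\Gamma^{\rm cyc}$ and $\kappa_{\mathfrak r}(\sigma_v)$ is a unit. After excluding finitely many $\gamma$, the image of $\Gamma_v$ in $\Gamma/\langle g\rangle$ therefore has rank at least two.

By (R1), (R2) and (R4), the non-regular points of $\{g=1\}$ form a set of dimension at most $b-3$. The set $\{g=g'=1\}$ is irreducible of dimension $b-2$, and by (2.2) the function $d(\xi)$ does not vanish identically on it. Remark 1.7 thus gives a regular point $x$ with $x(g)=1\neq x(g')$ at which the divisibility fails.

The elements $\tau_n$ of Proposition 1.6 exist, because $\kappa_{\mathfrak r}$ is totally ramified at $\mathfrak r$ and the anticyclotomic extension is disjoint over $K$ from the maximal abelian extension of $K^+$.

Take for $\lambda_i'$ the complex conjugate of $\lambda_i$. Its Frobenius is $g'$, so it is regular at $x$ by (R3), and $P_{\lambda_i'}(\xi)=(1-g')^2\neq0$. Let $\kappa_i$ be $\kappa_{\lambda_i}$ minus its complex conjugate, an anticyclotomic character. We obtain an irreducible $h\in(g-1,X_1,\dots,X_e)$ that divides $d(\xi')$ and is coprime to $\mathcal L(\xi')$.

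*Step 3: specialization.* We apply (P3) twice. First specialize $\Gamma^{\rm cyc}$ at a character of finite order, and let $\chi_1$ be its product with $\chi$. Then put $Y=\zeta-1$, with $\zeta$ of very large order. We can do this so that $h$ and $\mathcal L(\xi')$ stay coprime in $R[1/p]$, where $R=\mathcal O[[\Gamma^-]][[X_1,\dots,X_e]]$.

The family $\xi'$ becomes $\omega\psi$. Here $\psi$ is anticyclotomic, and $\omega=\chi_1\zeta^{\kappa_{\mathfrak r}}$ is, for each $n$, a character of $G_{K^+}$ of the same order as $\zeta$. We need the following observation.

$(*)$ *For each $a\in\mathbb Z$ there is a constant $c_a\neq0$ such that $d(\omega^a\psi)/c_a$ is integral. Modulo $\varpi$ it is a unit times the element $d(\psi)$ formed with $\Sigma^{\rm sp}$ and the $\lambda_i,\lambda'_i$ only. The same holds for $\mathcal L$, at each level $n$, and with the $\lambda_i,\lambda_i',X_i$ omitted.*

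To see this, replace $\chi_1^a$ by $1$. This changes nothing modulo the ideal $\mathfrak a$ generated by the values of $\chi_1^a-1$. Now Lemma 1.1(3) and (1.3) remove the non-split primes of $\Sigma$. As $\psi$ is trivial at these primes, they contribute the non-zero constant $c_a=\prod_v\zeta^{a\kappa_{\mathfrak r}}(P_v)$.

If $\chi_1^a=1$, then $\mathfrak a=0$. Otherwise $\zeta^a$ still has very large order. Since $\kappa_{\mathfrak r}(\sigma_v)$ is a unit, each factor of $c_a$ has at most twice the valuation of $\zeta^a-1$. In both cases $\mathfrak a\subseteq c_a\varpi\mathcal O$, which proves $(*)$.

*Step 4: the contradiction.* Put $\mathcal M=\prod_{a\not\equiv\pm1}\mathcal L(\omega^a\psi)$, where $a$ runs modulo the order of $\zeta$.

By $(*)$, the element $d(\omega\psi)/c_1$ has non-zero image in $\mathbb F[[\Gamma^-]]$. By (P1) it has finite Weierstrass degree $t$ in a suitable coordinate of $\Gamma^-$. Specialize all other coordinates of $R$ at a character of finite order. At level $n$, Corollary 2.3(2) says that every zero of $d(\omega\psi)$ is a zero of $\mathcal L(\omega\psi)\mathcal M$. Hence
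$$d(\omega\psi)/c_1\ \big|\ (\mathcal L(\omega\psi)\mathcal M)^t\tag{2.3}$$
after this specialization, at level $n$ and so in the limit. The Weierstrass remainder thus vanishes at all these characters, and (2.3) holds in $R$.

Let $\mathfrak P=(\zeta\gamma-1,X_1,\dots,X_e)$, a prime ideal of $R$. Modulo $\mathfrak P$, each pair $\lambda_i,\lambda_i'$ contributes to $\mathcal L(\omega^a\psi)$ the Euler factor
$$(1-\zeta^{a-1})^2(1-\zeta^{a+1})^2,$$
which is non-zero for $a\not\equiv\pm1$. The remaining factor is non-zero modulo $\mathfrak P$, by $(*)$ and the choice of $\gamma$. So $\mathcal M\notin\mathfrak P$.

The image of $h$ is non-zero and lies in $\mathfrak P$, so it has an irreducible factor in $\mathfrak P$. By (2.3) this factor divides $\mathcal L(\omega\psi)$. This contradicts the coprimality in Step 3 and proves the claim.

*Step 5: equality.* By (P2) and (2.2), the divisibility holds in $\mathbb Z_p[G][[\Gamma]]$. Project to $\mathbb Z_p[G][[\Gamma^-]]$, where the Euler factors at $\mathfrak r$ are units, and pass to the limit over $G$. We get $\mathcal L_\Sigma=z\,d_\Sigma$ for some $z\in\mathbb Z_p[[\mathcal G^+_\Sigma\times\Gamma^-]]$.

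We now use Wan's theorem ([Wa, Theorem 3]; see [BCS, §§2–3] for its hypotheses). It states that, in $\mathbb Z_p[[\Gamma^{\rm cyc}\times\Gamma^-]][1/p]$, the $p$-adic $L$-function of $A/K$ divides the characteristic ideal of the dual of the ordinary Selmer group. Its hypotheses hold by Section 1.1:

* the degree of $K^+$ is even, and $p>5$ is unramified, good and ordinary;
* all primes dividing $p\,\mathfrak n\,d_{K^+}$ split in $K/K^+$, and some finite prime ramifies;
* $A[p]$ has full image over $K$ and the same conductor as $A$, and $q_v\not\equiv-1\bmod p$ for $v\mid\mathfrak n$.

By interpolation, Wan's $L$-function is $\mathcal L_{\Sigma_p}$ up to a constant and a unit. The functional equation makes the convention $\sigma\mapsto\sigma^{-1}$ immaterial. By duality, the dual Selmer group is a subquotient of $\operatorname{coker}\Delta_{\Sigma_p}$, so its characteristic ideal divides $d_{\Sigma_p}$.

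Corollary 2.3(1) now shows that $\mathcal L_{\Sigma_p}$ divides $d_{\Sigma_p}\neq0$ integrally. After cancelling Euler factors, the image of $z$ in $\mathbb Z_p[[\Gamma^{\rm cyc}\times\Gamma^-]]$ is a unit. As $z$ lies in a local ring, it is a unit. ∎

### 2.4. Descent and the order of vanishing

Let $k'/k$ be one of the extensions $K/K^+$ and $K^+/F$. Let $d,\mathcal L$ belong to $A/k$, and let $d',\mathcal L'$ belong to its twist $A'$ by $k'/k$. By Shapiro's lemma and (1.2), the elements attached to $A/k'$ map, up to units, to
$$d_\Sigma d'_\Sigma\qquad\text{and}\qquad C_{k'/k}\,\mathcal L_\Sigma\mathcal L'_\Sigma$$
in the ring $\Lambda_\Sigma$ of $k$. Here $C_{k'/k}=\Omega(A,k)\Omega(A',k)/\Omega(A,k')$ is independent of $p$. We have used that the primes above $p$ split in $k'$.

**Proposition 2.5.** *For all but finitely many $p$ the following holds. If $d_\Sigma d'_\Sigma\doteq C_{k'/k}\mathcal L_\Sigma\mathcal L'_\Sigma$ for all $\Sigma$, then $d_\Sigma\doteq\mathcal L_\Sigma$ for all $\Sigma$.*

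*Proof.* Let $G$ be a finite quotient of $\mathcal G_\Sigma$, and choose a limit prime $\mathfrak r$ by Lemma 1.3. Apply Lemma 1.4 to $A[p]$ with the finite condition everywhere. Take $\tau$ non-trivial on $k'$, trivial in $G$, and with $\kappa_{\mathfrak r}(\tau)=1$. This gives a set $Q$ of Kolyvagin limit primes for $A$. In the same way we get a set $Q'$ for $A'$.

At a Kolyvagin prime for one of the two curves that is inert in $k'$, Frobenius acts on the $p$-torsion of the other curve with eigenvalues $-1$. So for the other curve the prime satisfies (R2) and has a unit Euler factor.

Put $\Gamma=\mathbb Z_p^3$ and
$$\Psi=\Bigl(\kappa_{\mathfrak r},\ \sum_{\lambda\in Q}\kappa_\lambda,\ \sum_{\lambda\in Q'}\kappa_\lambda\Bigr).$$
Let $\mathcal C$ be the cokernel of the limit of $\Delta_Q$ over $\mathbb F_p[[X]]$, where $X$ is the second coordinate. By (1.4) and Lemma 1.1(2) we have $X\mathcal C=X^2\mathcal C$. So $\mathcal C$ is finite and $d_Q\ne0$ in $\mathbb F_p[[X]]$. The same holds for $d'_{Q'}$ in the third coordinate. The primes of $\Sigma$ have non-trivial Frobenius in $\Gamma$. Hence $d(\Psi)d'(\Psi)$ is non-zero in $\mathbb F_p[[\Gamma]]$.

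In particular, the assumed identity is non-zero at some character of finite order, for some set of primes. So $C_{k'/k}$ is algebraic, and we discard the finitely many $p$ at which it is not a unit.

Let $\chi$ be a character of $G$ and $\xi=\chi\Psi$. We claim that $d(\xi)\mid\mathcal L(\xi)$. Delete from $\Sigma$ the primes where $\chi$ is unramified, and assume that the claim is false.

For $\lambda\in Q$ the group $\Gamma_\lambda$ has rank two. Choose a primitive $g$ outside the planes spanned by these groups, such that $d(\xi)d'(\xi)\notin(\varpi,g-1)$. By (R1), (R2) and (R3), only finitely many points of $\{g=1\}$ are not regular. By Remark 1.7 we can apply Proposition 1.6, with $\kappa_i=\kappa_{\lambda_i}$ and $\tau_n$ non-trivial on $k'$. Such $\tau_n$ exist because the three coordinates of $\Psi$ are totally ramified at different primes. (If $Q$ or $Q'$ is empty, replace the corresponding coordinate by $\kappa_{\mathfrak r'}$ for a further prime $\mathfrak r'$ from Lemma 1.3.)

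We obtain $h\in(g-1,X_1,\dots,X_e)$ that divides $d(\xi')$ but not $\mathcal L(\xi')$. By hypothesis $h$ then divides $\mathcal L'(\xi')$. But at $X_1=\dots=X_e=0$ this element is a unit times $\mathcal L'(\xi)$, which divides $d(\xi)d'(\xi)\notin(g-1)$. This is a contradiction.

By symmetry and (P2), we have $d\mid\mathcal L$ and $d'\mid\mathcal L'$ in $\mathbb Z_p[G][[\Gamma]]$. The product $dd'$ is not a zero divisor, so the hypothesis forces $d\doteq\mathcal L$.

Project to $\mathbb Z_p[G][[Y]]$, where $Y$ is the first coordinate. The Euler factors that appear are $Y^2$ or units, and we cancel them. Finally put $Y=0$ and let $G$ vary. ∎

**Theorem 2.6.** *There is a set $\mathcal P$ of primes of density one such that for every $p\in\mathcal P$:*

1. *for the pair $(A,F)$ and every $\Sigma$, the elements $\mathcal L_\Sigma$ and $d_\Sigma$ generate the same ideal of $\Lambda_\Sigma$;*
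2. *for every abelian $p$-extension $L/F$ with ramification bounded by $\mathfrak m$,*
$$\Theta_{\mathfrak m}(L/F)\in I^{r_p}\prod_{v\in S_{\mathfrak m}}I_v.$$

*Proof.* Fix $D_1$ and $D_2$. Theorem 2.4 gives the hypothesis of Proposition 2.5 for $K/K^+$; for $\Sigma\not\supseteq\Sigma_p$ we cancel the factors $P_v$. Two applications of that proposition give (1), and Proposition 1.2 gives (2). This covers all but finitely many $p$ that split completely in $\mathbb Q(\sqrt{D_1},\sqrt{D_2})$ and above which $A$ is ordinary.

By Dirichlet's theorem there are infinitely many admissible pairs $(D_1,D_2)$ with all entries coprime. The primes that split for at least one of the first $j$ pairs have density $1-(3/4)^j$. It remains to see that the primes below a supersingular prime have density zero.

Let $\mathbf G$ be the Zariski closure of the image of $G_{\mathbb Q}$ on $\operatorname{Ind}_F^{\mathbb Q}V_2A$, and put $N=12[\mathbf G:\mathbf G^\circ]$. If $A$ is supersingular at a prime above a large $p$, then the $N$-th power of some Frobenius at $p$ acts on $V_2A$ as a scalar.

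This closed condition contains no component $y_0\mathbf G^\circ$. Indeed, $\operatorname{PGL}(V_2A)$ is a simple factor of the adjoint group of $\mathbf G^\circ$. If its orbit under $y_0$ has length $j$, then $j\mid N$, and the elements $(y_0y)^j$ with $y\in\mathbf G^\circ$ induce all automorphisms of this factor. So the condition defines a closed set of Haar measure zero, and Chebotarev's theorem applies. ∎

**Remark 2.7.** Ordinarity enters through the theorems of Hung and Wan and through the use of $\Gamma^-$. We do not know how to replace these at supersingular primes.

Finally, we deduce the theorem of the introduction. Let $G_p$ be the maximal $p$-quotient of $G$. The ring $\mathbb Z_p[G]$ is the product of $\mathbb Z_p[G_p]$ and a ring in which $I$ is the unit ideal. Stickelberger elements of a fixed modulus are compatible with passing to subfields. So the order of vanishing can be computed in $\mathbb Z_p[G_p]$, where Theorem 2.6(2) applies.
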